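\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}^2}
\newcommand{\Kn}{\mathrm{K_n}}
\newcommand{\tb}{t_{\mathbf b}}
\newcommand{\xb}{x_{\mathbf b}}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\osc}{\operatorname{osc}_1}
\newcommand{\step}[2]{\medskip\noindent{\it Step #1. #2.}}

\begin{document}
\title{Large Temperature Differences in the Steady Boltzmann Theory}
\author{Claude}
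\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a gas of total mass $M$ in a bounded domain $\Omega\subset\R^d$, $1\le d\le 3$, governed by
\begin{align}
v\cdot\nabla_xF&=\frac1{\Kn}Q(F,F),&&(x,v)\in\Omega\times\R^3,\label{BE}\\
F(x,v)|_{n(x)\cdot v<0}&=\mu_\theta\int_{n(x)\cdot v'>0}F(x,v')\,n(x)\cdot v'\,dv',&&x\in\partial\Omega,\label{BC}
\end{align}
where $\mu_\theta=(2\pi\theta^2)^{-1}e^{-|v|^2/2\theta}$ and $\theta=\theta(x)$ is the wall temperature. For hard spheres between parallel plates, coaxial cylinders or concentric spheres, we construct a solution for all values of the two wall temperatures, of $M$ and of $\Kn$. It has a Gaussian upper bound and is continuous off the grazing rays. In a general domain, for cutoff hard potentials and bounded $M/\Kn$, we prove existence and uniqueness in a Gaussian class for an arbitrary ratio $\sup\theta/\inf\theta$, provided that $(M/\Kn)\|\theta-\theta_0\|_{L^1}$ is small for some constant $\theta_0$. The main new tool is an a priori $L^2$ bound on the density that needs no smallness.
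\end{abstract}

\tableofcontents

\section{Introduction and notation}

A gas enclosed by walls at unequal temperatures cannot reach equilibrium. Its steady states carry heat and are not explicit. Esposito, Guo, Kim and Marra \cite[Theorem 1.1]{EGKM} constructed such a state in a general domain at fixed Knudsen number, assuming that $\sup|\theta-\theta_0|$ is small. Their solution has a Gaussian bound, is locally unique, and is continuous away from grazing rays. Later work treats soft potentials \cite{DHWZ}, hydrodynamic limits \cite{EGKM2,EGMW}, Maxwell boundary conditions \cite{Me} and moving plates \cite{CZ}, again for a small variation of $\theta$. Large Knudsen numbers form a second perturbative regime \cite{Ma,Yu,KLT}. See \cite[Section 1.3]{EP} for a recent account of the subject.

Outside these regimes the closest results are due to Arkeryd and Nouri. They obtained weak $L^1$ solutions in a slab with diffuse reflection \cite{AN1}, and $L^1$ solutions between coaxial cylinders with given incoming data \cite{AN2}. These constructions use weak compactness and give no pointwise upper bound.

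Our aim is to obtain bounded solutions when the temperature difference is large. For hard spheres in the three classical geometries of heat transfer we remove every smallness assumption. In a general domain we replace uniform smallness by a weaker integral condition.

We write $Q(F,F)=Q^+(F,F)-\nu(F)F$, where
\[
Q^+(f,g)(v)=\int_{\R^3}\!\int_{\Sp}|u|^\gamma\, b\, f(v')g(v_*')\,d\sigma dv_*,\qquad
\nu(f)(v)=\int_{\R^3}|u|^\gamma f(v_*)\,dv_* .
\]
Here $u=v-v_*$, $v'=\frac12(v+v_*+|u|\sigma)$, $v_*'=\frac12(v+v_*-|u|\sigma)$ and $0\le\gamma\le1$. The function $b=b(\sigma\cdot u/|u|)\ge0$ is bounded and even, with $\int b\,d\sigma=1$; thus $Q^+$ is symmetric. Up to a constant absorbed in $\Kn$, these are the collision operators of \cite{EGKM}. Hard spheres have $\gamma=1$ and constant $b$.

The domain $\Omega$ is bounded and connected, with $C^2$ boundary and outer normal $n$. We split $v=(\bar v,\hat v)\in\R^d\times\R^{3-d}$ and regard $\R^d$ as a subspace of $\R^3$. The sets $\gamma_+,\gamma_-,\gamma_0\subset\partial\Omega\times\R^3$ are those where $n\cdot v$ is positive, negative and zero, and $d\gamma=|n\cdot v|\,dS\,dv$. For $\bar v\ne0$ let
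\[
\tb(x,v)=\sup\{t\ge0:\ x-s\bar v\in\Omega\text{ for }0<s<t\},\qquad \xb=x-\tb\bar v .
\]
The grazing rays form the set
\[
\mathfrak S=\gamma_0\cup\{(x,v)\in\overline\Omega\times\R^3:\ \bar v\neq0,\ n(\xb)\cdot v=0\},
\]
which equals $\gamma_0$ if $\Omega$ is convex. The wall temperature is measurable, with
\[
0<\theta_-\le\theta(x)\le\theta_+<\infty ,
\]
where $\theta_\pm$ are arbitrary. A \emph{solution} is a function $F\ge0$, with $\vv^kF$ bounded for every $k$, that satisfies (\ref{BE}) along almost every characteristic and satisfies (\ref{BC}). Its mass is $\iint F\,dxdv$ and its density is $\rho=\int F\,dv$. We use $\vv=(1+|v|^2)^{1/2}$, and we write $|\cdot|_p$ for Lebesgue norms on $\partial\Omega$ and $\|\cdot\|_p$ for the other Lebesgue norms.

A \emph{shell} is an interval $(R_1,R_2)$ if $d=1$, and a domain $\{R_1<|x|<R_2\}$ if $d=2,3$, with $R_1>0$. A function on a shell is \emph{symmetric} if it is invariant under orthogonal maps of $\hat v$ and, for $d=2,3$, under simultaneous orthogonal maps of $x$ and $\bar v$.

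\begin{theorem}\label{main1}
Let $\gamma=1$, let $\Omega$ be a shell, and let $\theta=\theta_i$ on $|x|=R_i$. For all $\theta_1,\theta_2,M,\Kn>0$, the problem (\ref{BE})--(\ref{BC}) has a symmetric solution of mass $M$.

Moreover, given $\theta_\pm$ and $\Lambda>0$, there are $c,C,\zeta>0$ such that, if $\theta_i\in[\theta_-,\theta_+]$ and $M/\Kn\le\Lambda$, every symmetric solution of mass $M$ satisfies
\[
F(x,v)\le CMe^{-\zeta|v|^2},\qquad \rho(x)\ge cM,
\]
and is continuous outside $\mathfrak S$.
\end{theorem}

The collision kernel is not truncated at small velocities. In the slab, the theorem gives bounded continuous solutions where \cite{AN1} gives $L^1$ solutions. For $d=2,3$ we know of no earlier existence theorem for (\ref{BE})--(\ref{BC}) covering all these parameters, even in $L^1$.

For general domains put $\osc\theta=\min_{\theta_0\in[\theta_-,\theta_+]}|\theta-\theta_0|_1$.

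\begin{theorem}\label{main2}
Fix $\Omega$, $b$, $0\le\gamma\le1$, $\theta_\pm$ and $0<\zeta<\frac1{2\theta_+}$. There is $K_0$ such that for all $K\ge K_0$ and $\Lambda>0$ there is $\delta>0$ with the following property. If
\begin{equation}\label{small}
0<\frac M{\Kn}\le\Lambda,\qquad \frac M{\Kn}\,\osc\theta\le\delta,
\end{equation}
then (\ref{BE})--(\ref{BC}) has exactly one solution of mass $M$ with $F\le KMe^{-\zeta|v|^2}$. This solution obeys the same bound with $K_0$. If $\theta$ is continuous, it is continuous outside $\mathfrak S$.
\end{theorem}

Condition (\ref{small}) includes the regime of \cite{EGKM}, and every temperature profile at large Knudsen number. At any fixed Knudsen number it also allows small parts of the wall to be much hotter or colder than the rest. Combining the theorems gives uniqueness with no restriction on the size of the solution.

\begin{corollary}\label{cor}
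In the setting of Theorem \ref{main1}, given $\theta_\pm$ and $\Lambda$, there is $\delta>0$ such that the symmetric solution of mass $M$ is unique if $M/\Kn\le\Lambda$ and $(M/\Kn)|\theta_1-\theta_2|\le\delta$.
\end{corollary}

One would like existence in every domain with no smallness at all. We do not prove this. Theorem \ref{main1} for $\gamma<1$, uniqueness for large data, and the dynamical stability of our solutions are also left open. The constant $\delta$ comes from a compactness argument and is not explicit.

The obstacle to large data is that the conservation laws allow the gas to collect in a cold, dense layer. We exclude this by following particles from their last collision. The first ingredient is geometric: a radial distribution of finite mass has bounded optical depth in most directions, from every point. The second is that the particles produced by collisions cannot concentrate in a small set of directions, even when counted with the weight $1/|v|$. Together these bound the collision rate of fast particles by the energy flux at the wall. The entropy production, used as by Arkeryd and Nouri \cite{AN1}, then shows that the region of high density has small mass. That region is therefore almost transparent to most newly scattered particles, which leads to
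\[
\int\rho^2\le C+\frac12\int\rho^2 .
\]
This $L^2$ bound controls $\sup\rho$ by the logarithm of a weighted supremum of $F$. Conversely, that supremum is bounded by a power of the low moments of $F$, and the estimate closes. The geometric ingredient fails without symmetry, since a small mass near a point can be opaque in all directions.

Section 2 collects facts on transport and collisions. Sections 3 and 4 contain the $L^2$ and $L^\infty$ estimates in a shell. Section 5 turns a priori bounds into existence. The theorems are proved in Section 6.

\section{Background}

Write $\cF F(x)=\int_{n\cdot v>0}F\,n\cdot v\,dv$ for the outgoing flux. A \emph{normalized solution} is a triple $(F,J,\alpha)$ with $\alpha\ge0$, where $F$ solves, in the sense above,
\[
v\cdot\nabla_xF=\alpha Q(F,F),\qquad F|_{\gamma_-}=J\mu_\theta,\qquad J=\cF F,\qquad \frac1{|\partial\Omega|}\int_{\partial\Omega}J=1 .
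\]
A solution that is positive at a point of a characteristic stays positive up to its exit. Hence a solution of mass $M>0$ has positive mean flux. Dividing by that flux gives a normalized solution with $\alpha\|F\|_1=M/\Kn$. Conversely, for such a normalized solution, $MF/\|F\|_1$ solves (\ref{BE})--(\ref{BC}).

We use weights $w=\vv^ke^{\zeta|v|^2}$ with $k\ge8$ and $0<\zeta<1/(2\theta_+)$, and the norms
\[
\|f\|_w=\|wf\|_\infty,\qquad \|f\|_{\infty,1}=\operatorname*{ess\,sup}_x\int|f|\,dv .
\]
Let $\underline\mu(v)$ and $\overline\mu(v)$ be the minimum and maximum of $\mu_\theta(v)$ over $\theta\in[\theta_-,\theta_+]$. A \emph{chord} is a characteristic running from $\gamma_-$ to $\gamma_+$. Recall from \cite{CIP} that transport along chords preserves the flux measure, and that
\begin{equation}\label{chord}
\iint_{\Omega\times\R^3}h\,dxdv=\int_{\gamma_+}\int_0^{\tb}h(x-t\bar v,v)\,dt\,d\gamma .
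\end{equation}

Since $\int_0^\infty\mu_\theta(t\omega)t^3dt=1/\pi$ for every $\theta$, the outgoing flux of $(J\mu_\theta)(\xb,v)$ is
\[
\cV J(x)=\frac1\pi\int_{\omega\in\Sp,\ n\cdot\omega>0}J(\xb(x,\omega))\,n\cdot\omega\,d\omega .
\]

\begin{lemma}\label{view}
The operator $\cV$ has a bounded, symmetric, non-negative kernel, and $\cV1=1$. Its bounded fixed points are constant. If $J_j$ is bounded and $|J_j-\cV J_j|_\infty\to0$, then a subsequence converges uniformly to a constant.
\end{lemma}

\begin{proof}
For $d=1$, $\cV$ exchanges the two endpoints. For $d=2,3$ its kernel is
\[
c_d\,|n(x)\cdot(x-y)|\,|n(y)\cdot(x-y)|\,|x-y|^{-d-1}
\]
if the open segment $(x,y)$ lies in $\Omega$, and zero otherwise. It is bounded because $|n(x)\cdot(x-y)|\lesssim|x-y|^2$.

If $J=\cV J$, the integral of $(J(x)-J(y))^2$ against the kernel vanishes. Hence $J$ takes one constant value near both ends of any chord that is transversal at both ends. By Sard's theorem every boundary point is an end of such a chord, so $J$ is locally constant. If it were not constant, $\partial\Omega$ would split into nonempty closed sets $\{J=c\}$ and $\{J\ne c\}$. Since $\Omega$ is connected, one of its points is equidistant from them. A ball in $\Omega$ then touches both sets, and the chord joining the contact points gives a contradiction.

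Finally, extract $J_j\rightharpoonup J$ weakly-$*$. As the kernel is bounded, $\cV J_j\to\cV J$ in $L^1$. Thus $J_j\to J=\cV J$ in $L^1$, and a second application of $\cV$ makes the convergence uniform.
\end{proof}

Under the uniform measure in $\sigma$, the variable $v'\cdot e$ is uniform on an interval of length $|u||e|$. Therefore
\begin{equation}\label{arch}
|u|\int_{\Sp}\psi(v'\cdot e)\,b\,d\sigma\lesssim\int_\R\psi\qquad(\psi\ge0,\ |e|\ge1).
\end{equation}
Carleman's representation \cite{Ca,GPV} gives, for $f,g\ge0$,
\begin{equation}\label{carl}
Q^+(f,g)(v)\lesssim\int_{\R^3}\frac{f(v')}{|v-v'|}\int_{\Pi}g(v_*')\,|v'-v_*'|^{\gamma-1}dS(v_*')\,dv',
\end{equation}
where $\Pi$ is the plane through $v$ orthogonal to $v-v'$. The measure on the right is symmetric in $v'$ and $v_*'$, and $|v'|^2+|v'_*|^2\ge|v|^2$ on its support.

\begin{lemma}\label{gain}
For functions $f,g$ of $v$, and every $\varepsilon>0$,
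\begin{align}
w|Q^+(f,g)|&\lesssim\vv^{\gamma-1}\|f\|_w\|g\|_w,\label{g1}\\
w|Q^+(f,g)|+\|g\|_w|\nu(f)|&\le\vv^\gamma\|g\|_w\big(\varepsilon\|f\|_w+C_\varepsilon\|f\|_1\big).\label{g2}
\end{align}
\end{lemma}

\begin{proof}
Conservation of energy gives
\[
\frac{w(v)}{w(v')w(v_*')}\lesssim e^{-\zeta|v_*|^2}\big(\langle v'\rangle^{-k}+\langle v_*'\rangle^{-k}\big).
\]
By (\ref{arch}), the $b\,d\sigma$-integral of the last factor is $O(\langle u\rangle^{-1})$. This proves (\ref{g1}), and hence the bound on $Q^+$ in (\ref{g2}) for large $|v|$. For bounded $|v|$, (\ref{carl}) gives, for every $r>0$,
\[
|Q^+(f,g)|\lesssim\|g\|_w\int\frac{|f(v')|}{|v-v'|}dv'\lesssim\|g\|_w\big(r^2\|f\|_\infty+r^{-1}\|f\|_1\big).
\]
For $\nu$, use $|u|\le\vv\langle v_*\rangle$ and split the integral at a large value of $|v_*|$.
\end{proof}

The next lemma is a bounded version of Lions' compactness theorem \cite{Li}.

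\begin{lemma}\label{comp}
Suppose $f_j$, $g_j$, $\vv^{-1}v\cdot\nabla_xf_j$ and $\vv^{-1}v\cdot\nabla_xg_j$ are bounded in $\|\cdot\|_w$, and $f_j\rightharpoonup f$, $g_j\rightharpoonup g$ weakly-$*$. Then $\nu(f_j)\to\nu(f)$ and $Q^+(f_j,g_j)\to Q^+(f,g)$ in $L^1_{loc}(\overline\Omega\times\R^3)$.
\end{lemma}

\begin{proof}
If $f_j$ and $v\cdot\nabla_xf_j$ are bounded in $L^2$, their averages against test functions of $v$ are relatively compact in $L^2_{loc}$ \cite{GLPS}. With the Gaussian bound, this gives the assertion on $\nu$. Next,
\[
\int\varphi\, Q^+(f_j,g_j)\,dv=\iint f_j(v)g_j(v_*)\Phi(v,v_*)\,dvdv_* ,\qquad |\Phi|\le\|\varphi\|_\infty|u|^\gamma .
\]
Approximating $\Phi$ by finite sums of tensor products shows that these averages converge in $L^1(\Omega)$. By \cite{BD}, $\|\nabla_vQ^+(h,h)\|_2\lesssim\|\vv^3h\|_2^2$ for our kernels. By polarization and (\ref{g1}), $Q^+(f_j,g_j)$ is bounded in $L^\infty_xH^1_v$. Convergence of its averages therefore implies strong convergence.
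\end{proof}

The solution of $v\cdot\nabla_xG+aG=S$ with $G|_{\gamma_-}=J\mu_\theta$ is
\begin{equation}\label{mild}
G[a,S,J,\theta]=e^{-\tau(\tb)}(J\mu_\theta)(\xb,v)+\int_0^{\tb}e^{-\tau(t)}S(x-t\bar v,v)\,dt,
\end{equation}
where $\tau(t)=\int_0^ta(x-s\bar v,v)ds$. For $a>0$ this is a convex combination of the boundary value and of values of $S/a$. Hence
\begin{equation}\label{max}
|G(x,v)|\le\max\Big\{|J|_\infty\overline\mu(v),\ \sup_y\frac{|S(y,v)|}{a(y,v)}\Big\}.
\end{equation}
We set $\cG(F,J,\alpha)=G[\alpha\nu(F),\alpha Q^+(F,F),J,\theta]$. If $\nu(F)>0$, then for all $\alpha\ge0$
\begin{equation}\label{N}
\|\cG(F,J,\alpha)\|_w\le\cN(F,J):=\max\Big\{|J|_\infty\|\overline\mu\|_w,\ \Big\|\frac{Q^+(F,F)}{\nu(F)}\Big\|_w\Big\}.
\end{equation}

\begin{lemma}\label{transport}
Consider data with $0\le a\lesssim\vv$, $w|S|\lesssim\vv$ and $|J|\lesssim1$, uniformly in $j$. Let $G_j=G[a_j,S_j,J_j,\theta_j]$.

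(i) Suppose $a_j\to a$ and $S_j\to S$ in $L^1_{loc}$, $\theta_j\to\theta$ in $L^1$, and $J_j\rightharpoonup J$ weakly-$*$. Let $G=G[a,S,J,\theta]$. Then $\cF G_j\to\cF G$ in $L^1$. If $J_j\to J$ in $L^1$, then also $|\bar v|G_j\to|\bar v|G$ in $L^1$.

(ii) Let $\tilde G_j$ correspond to a second sequence of data, and suppose
\begin{equation}\label{hyp}
|a_j-\tilde a_j|+w|S_j-\tilde S_j|\le\vv h_j(x),\qquad h_j\lesssim1,\quad\|h_j\|_1\to0 .
\end{equation}
Then
\[
|G_j-\tilde G_j|\le|(J_j\mu_{\theta_j}-\tilde J_j\mu_{\tilde\theta_j})(\xb,v)|+r_j,\qquad\sup_{x\in\overline\Omega}\int|\bar v|\,r_j\,dv\to0 .
\]
In particular, $|\cF G_j-\cF\tilde G_j|_\infty\lesssim|J_j-\tilde J_j|_1+|\theta_j-\tilde\theta_j|_1+o(1)$.
\end{lemma}

\begin{proof}
We use $|\bar v|\tb\le\operatorname{diam}\Omega$ throughout.

(i) By (\ref{chord}), along a subsequence $a_j$ and $S_j$ converge in $L^1$ on almost every chord. Dominated convergence lets us replace $a_j,S_j,\theta_j$ by their limits. The remaining dependence of $\cF G$ on $J$ is through a kernel dominated by that of $\cV$, so it is compact. The last assertion again follows by dominated convergence.

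(ii) Formula (\ref{mild}) gives a remainder with
\[
|\bar v|r_j\lesssim\frac{\vv^2}{w},\qquad r_j\lesssim\frac{\vv^2}w\Big(1+\frac1{|\bar v|}\Big)\int_0^{\tb}h_j(x-t\bar v)\,dt .
\]
The first bound makes the contribution of $|\bar v|<\varepsilon$ small with $\varepsilon$. For $|\bar v|\ge\varepsilon$ we pass from velocity to position, as in \cite{Vi,Guo}. Polar coordinates bound this contribution by $C_\varepsilon\int_\Omega h_j(y)|x-y|^{1-d}dy\lesssim C_\varepsilon\|h_j\|_4\to0$. The flux estimate follows from Lemma \ref{view}.
\end{proof}

By (\ref{g2}), condition (\ref{hyp}) holds for $\cG(F_j,J_j,\alpha_j)$ and $\cG(F,J,\alpha)$ whenever $\alpha_j\to\alpha$ and $F_j\to F$ in $L^1$ with $\|F_j\|_w$ bounded.

We end with the balance laws. The entropy production is
\[
D(x)=\frac14\iiint|u|^\gamma b\,(F'F_*'-FF_*)\log\frac{F'F_*'}{FF_*}\,d\sigma dv_*dv .
\]

\begin{lemma}\label{balance}
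Every normalized solution satisfies, with $c=c(\Omega,\theta_-)>0$,
\[
\int_{\gamma_+}|v|^2F\,d\gamma\le4\theta_+|\partial\Omega|,\qquad\iint|\bar v|^2F\ge c,\qquad\alpha\int_\Omega D\le2\theta_+|\partial\Omega|\Big(\frac1{\theta_-}-\frac1{\theta_+}\Big).
\]
In particular, $\|F\|_w\le K$ implies $\|F\|_1\ge c_K>0$.
\end{lemma}

\begin{proof}
Conservation of energy gives $\int_{\gamma_+}|v|^2Fd\gamma=\int_{\gamma_-}|v|^2Fd\gamma=4\int\theta J$. Testing with $v\cdot\Psi(x)$, where $\Psi$ is a $C^1$ extension of $n$, gives
\[
\iint|\bar v|^2F\gtrsim\int_{\gamma_-}|n\cdot v|F\,d\gamma\gtrsim1 .
\]
The lower bound on the mass follows by the Cauchy--Schwarz inequality.

The positive part of $Q\log F$ is at most $Q^+\log_+F+\nu F\log_-F$, which is integrable. So we may integrate the equation for $F\log F$ over the chords, and the usual symmetrization gives
\[
\alpha\int D=\int_{\gamma_-}F\log F\,d\gamma-\int_{\gamma_+}F\log F\,d\gamma .
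\]
By Jensen's inequality, $\int_{\gamma_+}F\log(F/\mu_\theta)d\gamma\ge\int J\log J=\int_{\gamma_-}F\log(F/\mu_\theta)d\gamma$. This is the Darroz\`es--Guiraud inequality \cite{CIP}. The net mass flux vanishes at each boundary point, so
\[
\alpha\int D\le\int_{\gamma_+}\frac{|v|^2}{2\theta}F\,d\gamma-\int_{\gamma_-}\frac{|v|^2}{2\theta}F\,d\gamma .
\]
The energy balance completes the proof.
\end{proof}

\section{$L^2$ Estimate of the Density}

In this section and the next, $\gamma=1$, $\Omega$ is a shell, and $(F,J,\alpha)$ is a symmetric normalized solution with $\alpha\|F\|_1\le\Lambda$. Constants depend only on $\Omega,b,\theta_\pm,\Lambda$. We write $\nu=\nu(F)$, $Q^+=Q^+(F,F)$, $e_x=x/|x|$, and
\[
m(x)=\int|v|F\,dv,\qquad E(x)=\int\vv^2F\,dv .
\]
Our goal here is the following bound.

\begin{proposition}\label{L2}
We have $\rho\gtrsim1$, $\nu\gtrsim\vv$ and $\alpha\int_\Omega\rho E\,dx\lesssim1$.
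\end{proposition}

The field $\int vF\,dv$ is radial and divergence free, and it vanishes at the walls. It is therefore zero, and Jensen's inequality gives
\begin{equation}\label{nu}
\rho|v|\le\nu\le\rho|v|+m .
\end{equation}
We need two lemmas on directions.

\begin{lemma}\label{visible}
Let $g=g(|x|)\ge0$ vanish outside $\Omega$, and put $Xg(x,\omega)=\int_\R g(x+\ell\bar\omega)\,d\ell$ for $\omega\in\Sp$. Then for every $x\in\Omega$ and $L>0$,
\[
\big|\{\omega:\ Xg(x,\omega)>L\|g\|_1\}\big|\lesssim L^{-1/2}.
\]
\end{lemma}

\begin{proof}
We claim that $\int_{\Sp}|\omega\cdot e_x|\,Xg\,d\omega\lesssim\|g\|_1$. For $d=1$ this holds because $Xg=\|g\|_1/|\omega_1|$. For $d=2,3$, let $\phi\in[0,\pi/2]$ be the angle between $x$ and the line $\R\bar\omega$, and let $p=|x|\sin\phi$. Then
\[
|\omega\cdot e_x|\,Xg=2\cos\phi\int_{r>p}\frac{g(r)\,r\,dr}{\sqrt{r^2-p^2}} .
\]
The distribution of $\phi$ has bounded density, and $dp=|x|\cos\phi\,d\phi$. The claim follows from $\int_0^r(r^2-p^2)^{-1/2}dp=\pi/2$. Now discard the band $|\omega\cdot e_x|<L^{-1/2}$ and use Chebyshev's inequality on the rest.
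\end{proof}

\begin{lemma}\label{direction}
For all $v\ne v_*$ and measurable $U\subset\Sp$,
\[
|u|\int_{\Sp}\one_U\Big(\frac{v'}{|v'|}\Big)\frac{b\,d\sigma}{|v'|}\lesssim|U|^{1/2}.
\]
Consequently $\int_{v/|v|\in U}|v|^{-1}Q^+dv\lesssim|U|^{1/2}\rho^2$.
\end{lemma}

\begin{proof}
Let $V=(v+v_*)/2$ and $\varrho=|u|/2$, so that $|u|\,d\sigma=4\delta_0(|v'-V|^2-\varrho^2)\,dv'$. Write $v'=t\omega$ and $\Delta=(\omega\cdot V)^2+\varrho^2-|V|^2$. Up to a constant, the integral is at most
\[
\int_U\int_0^\infty\delta_0\big((t-\omega\cdot V)^2-\Delta\big)\,t\,dt\,d\omega\le\int_{U\cap\{\Delta>0\}}\Big(1+\frac{|\omega\cdot V|}{\sqrt\Delta}\Big)d\omega .
\]
If $|V|\le\varrho$, the last integrand is at most $2$. Otherwise put $z=|\omega\cdot V|/|V|$ and $z_0=(1-\varrho^2/|V|^2)^{1/2}$. The integrand is then at most $1+(z-z_0)^{-1/2}$. Since $z$ is uniformly distributed on $[0,1]$, the bound follows. The second assertion follows from the weak form of $Q^+$.
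\end{proof}

\begin{proof}[Proof of Proposition \ref{L2}]
Put
\[
A=\alpha\int_\Omega m\,dx,\qquad Y(s)=\alpha\iint_{|v|>s}|v|^2\nu F\,dxdv .
\]
If $\alpha=0$, only Step 3 is needed.

\step1{Collisions of fast particles} We prove that, for every $s>0$,
\begin{equation}\label{Y}
Y(s)\le Ce^{CA/s}.
\end{equation}
Let $g=\alpha(\rho+2m/s)$, so that $\|g\|_1\le\Lambda+2A/s$. For $|v|\ge s/2$, (\ref{nu}) bounds the integral of $\alpha\nu$ along the chord through $(x,v)$ by $Xg(x,v/|v|)$. Let $U_x$ be the exceptional set of Lemma \ref{visible}, with $L$ to be fixed. By (\ref{mild}), (\ref{chord}) and Lemma \ref{balance},
\begin{equation}\label{escape}
e^{-L\|g\|_1}\,\alpha\int_\Omega\int_{|v|\ge s/2,\ v/|v|\notin U_x}|v|^2Q^+\,dvdx\le\int_{\gamma_+}|v|^2F\,d\gamma\lesssim1 .
\end{equation}

Consider a pair with $|v|>s$ and $|u|\ge|v|/2$, and regard $b\,d\sigma$ as a probability. Since $b$ is even and $|v'|^2+|v_*'|^2\ge|v|^2$, we have $|v'|^2\ge|v|^2/2$ with probability at least $1/2$. Also $|v'|\le3|u|$. By Lemma \ref{direction}, the probability that $v'/|v'|\in U_x$ is thus at most $C|U_x|^{1/2}$. Fix $L$ so that this is at most $1/4$. The inner integral in (\ref{escape}) is then at least
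\[
\frac18\int_{|v|>s}|v|^2F(v)\int_{|u|\ge|v|/2}|u|F(v_*)\,dv_*dv\ge\frac1{16}\int_{|v|>s}|v|^2\nu F\,dv .
\]
Here we used that the pairs with $|u|<|v|/2$ contribute at most $\rho|v|/2\le\nu/2$ to $\nu$. This proves (\ref{Y}).

\step2{Estimate of $A$} On each chord, $F$ is at most its exit value plus the integral of $\alpha\nu F$. Hence $\iint_{|v|>s}|\bar v||v|^2F\lesssim1+Y(s)$, and Lemma \ref{balance} gives
\begin{equation}\label{alpha}
c\le\iint|\bar v|^2F\le\frac{s^2\Lambda}\alpha+\frac{C(1+Y(s))}s .
\end{equation}
By the Cauchy--Schwarz inequality and (\ref{nu}),
\[
\Big(\int_{|v|>s}|v|F\,dv\Big)^2\le\frac1s\int_{|v|>s}|v|^2\nu F\,dv .
\]
It follows that
\begin{equation}\label{A}
A\le s\Lambda+\big(\alpha|\Omega|Y(s)/s\big)^{1/2}.
\end{equation}
Choose $s=s_0+A/(2\Lambda)$. Then $A/s\le2\Lambda$, so $Y(s)\lesssim1$ independently of $s_0>0$. Fix $s_0$ so that the last term of (\ref{alpha}) is at most $c/2$. This gives $\alpha\lesssim s^2$, and (\ref{A}) becomes
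\[
A/2\le s_0\Lambda+C\big(s_0+A/(2\Lambda)\big)^{1/2}.
\]
Hence $A\lesssim1$, and $Y(s)\le C_s$ for every $s>0$.

\step3{Lower bound} The flux $J$ is constant on each wall, and $J\ge1$ on one of them. For $x\in\Omega$, the backward rays reach that wall for all directions in a cap of fixed size around $e_x$ or $-e_x$. Apply Lemma \ref{visible} to $g=\alpha(\rho+m)$, whose integral is bounded. We get $Xg\lesssim1$ on at least half of the cap. The boundary term in (\ref{mild}) gives
\[
F(x,\cdot)\gtrsim1\quad\text{on a set }W_x\subset\{1\le|v|\le2\},\qquad|W_x|\gtrsim1 .
\]
Therefore $\rho\gtrsim1$ and $\nu\gtrsim\vv$.

\step4{The dense region has small mass} By (\ref{arch}) we can fix $\eta\in(0,\frac12)$ such that, whenever $|u|\ge\frac12$, both $|v'|$ and $|v_*'|$ exceed $\eta$ with probability at least $1/2$. Let $P(x)=\int_{|v|>\eta}|v|^2F\,dv$. Then $\alpha\int\rho P\le Y(\eta)/\eta\lesssim1$.

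Let $p$ and $p'$ be the integrals of $|u|bFF_*$ and $|u|bF'F_*'$ over
\[
\{(v,v_*,\sigma):\ |v|\le\tfrac12,\ v_*\in W_x,\ |v'|>\eta,\ |v_*'|>\eta\}.
\]
Step 3 gives $p\ge c(\rho-4P)$. Changing to the variables $(v',v_*')$ gives $p'\lesssim P^2$. The function $(p-p')\log(p/p')$ is non-negative, convex and homogeneous of degree one. Hence
\[
4D\ge(p-p')\log(p/p').
\]
For large $R$, this yields $D\gtrsim\rho\log R$ wherever $\rho>R$ and $P\le R^{1/4}$. By Lemma \ref{balance},
\begin{equation}\label{dense}
\alpha\int_{\rho>R}\rho\,dx\le\varepsilon_R:=\frac C{\log R}+\frac C{R^{1/4}} .
\end{equation}

\step5{Estimate of $Z=\alpha\int\rho^2$} Let $g=\alpha\rho\one_{\rho>R}$. By (\ref{mild}) and (\ref{chord}),
\[
\iint gF=\int_{\gamma_-}F\,\Psi\,d\gamma+\alpha\iint Q^+\Psi,
\]
where
\[
\Psi(x,v)=\int_0^{\tb(x,-v)}g(x+t\bar v)\exp\Big(-\alpha\int_0^t\nu(x+s\bar v,v)\,ds\Big)dt .
\]
Since $\alpha\nu\ge g|v|$, we have $\Psi\le|v|^{-1}\min\{1,Xg(x,v/|v|)\}$. In particular the boundary term is bounded. By (\ref{dense}) and Lemma \ref{visible}, $Xg(x,\cdot)\le\varepsilon_R^{1/2}$ outside a set of measure $O(\varepsilon_R^{1/4})$. Lemma \ref{direction}, applied to that set and to $\Sp$, gives $\int Q^+\Psi\,dv\lesssim\varepsilon_R^{1/8}\rho^2$. Therefore
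\[
Z\le R\Lambda+C+C\varepsilon_R^{1/8}Z .
\]
As $Z$ is finite, a fixed large $R$ gives $Z\lesssim1$. Finally, $\alpha\int\rho E\le2Z+2Y(1)$.
\end{proof}

\section{$L^\infty$ Estimate}

We keep the assumptions of Section 3 and now prove a pointwise bound.

\begin{proposition}\label{Linf}
There are a weight $w=\vv^ke^{\zeta|v|^2}$ and a constant $K$, depending only on $\Omega,b,\theta_\pm,\Lambda$, such that $\|F\|_w\le\cN(F,J)\le K$.
\end{proposition}

Two estimates of the gain term are needed. The second is of the type used for the spatially homogeneous equation by Carleman \cite{Ca} and Arkeryd \cite{Ar}; Gaussian bounds in that setting are proved in \cite{GPV}.

\begin{lemma}\label{point}
Let $f=f(v)\ge0$. Then
\begin{equation}\label{p1}
Q^+(f,f)\lesssim\|f\|_\infty^{5/6}\|f\|_1^{2/3}\nu(f)^{1/2}.
\end{equation}
For $k\ge8$ and $|v|\ge1$, with $C_0$ independent of $k$,
\begin{equation}\label{p2}
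\vv^kQ^+(f,f)\le\|\vv^kf\|_\infty\Big\{\frac{C_0}k\|f\|_1|v|+C_k\|f\|_\infty^{1/3}\|\vv^2f\|_1^{2/3}|v|^{2/3}\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $v$. Let $h(\omega)=\int_0^\infty f(v+t\omega)\,t\,dt$, and let $\tilde h(\omega)$ be the integral of $h$ over the great circle orthogonal to $\omega$. By (\ref{carl}), $Q^+(f,f)(v)\lesssim\int_{\Sp}h\tilde h$. Splitting the $t$-integral at the optimal point gives
\[
\|h\|_2^2\lesssim\|f\|_\infty\nu(f)(v),\qquad\|h\|_{3/2}^{3/2}\lesssim\|f\|_\infty^{1/2}\|f\|_1 .
\]
Moreover,
\[
\|\tilde h\|_2^2=2\iint\frac{h(\omega)h(\omega')}{|\omega\times\omega'|}\,d\omega d\omega'\lesssim\|h\|_{3/2}^2 ,
\]
by Young's inequality, since the kernel is uniformly in $L^{3/2}$ in each variable. This proves (\ref{p1}).

For (\ref{p2}), assume $f\le\vv^{-k}$. By symmetry we may restrict (\ref{carl}) to $|v_*'|\ge|v'|$, where $|v_*'|^2\ge|v|^2/2$. If $|v'|\le|v|/\sqrt k$, then $|v-v'|\ge|v|/2$ and $\operatorname{dist}(0,\Pi)^2\ge(1-1/k)|v|^2$. Hence
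\[
\int_\Pi f\le\frac{2\pi}{k-2}\big(1+\operatorname{dist}(0,\Pi)^2\big)^{1-k/2}\le\frac Ck\vv^{2-k},
\]
which gives the first term. For the other $v'$, the restricted integral over $\Pi$ is at most $C_k\vv^{2-k}$, and
\[
\int_{|v'|>|v|/\sqrt k}\frac{f(v')}{|v-v'|}dv'\lesssim\|f\|_\infty^{1/3}\big(k|v|^{-2}\|\vv^2f\|_1\big)^{2/3}.
\]
This gives the second term.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Linf}]
Fix $k\ge\max\{8,8C_0\}$. Put $H=\|\vv^kF\|_\infty$ and $\bar E=\|E\|_\infty$. Both are finite, $\bar E\gtrsim1$, and $J\lesssim1$ by symmetry.

\step1{A logarithmic bound} We show that
\begin{equation}\label{log}
\bar E\lesssim\log(2+H).
\end{equation}
Fix $r\in(R_1,R_2)$ and $0<\varepsilon\le\frac12$. At $|x|=r$, the velocities with $|v\cdot e_x|<\varepsilon$ or $|v|>1/\varepsilon$ contribute $O(H\varepsilon)$ to $E$. The boundary term of (\ref{mild}) contributes $O(1)$.

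For $(y,v)\in\Omega\times\R^3$, let $\xi_r(y,v)$ be the absolute radial velocity with which the line $y+\R\bar v$ crosses $|x|=r$. Set
\[
\varphi(y,v)=\xi_r^{-1}\one_{\{\xi_r\ge\varepsilon,\ |v|\le1/\varepsilon\}},
\]
with $\varphi=0$ if there is no crossing. This function is constant on each chord, and a chord crosses $|x|=r$ at most twice. Integrate the collision term of (\ref{mild}) against $\vv^2\varphi\,|v\cdot e_x|\,dS\,dv$ on $|x|=r$. Since $E$ is radial, we get
\begin{equation}\label{Er}
E(r)\lesssim1+H\varepsilon+\alpha\iint\vv^2\varphi\,Q^+\,dydv .
\end{equation}

Write $\bar v=\xi e_y+v_T$ with $v_T\perp e_y$. Conservation of angular momentum gives
\[
\xi_r^2=\xi^2-\kappa|v_T|^2,\qquad\kappa=|y|^2/r^2-1 .
\]
Let $\psi(t)=\one_{|t|\le2/\varepsilon}/\max\{|t|,\varepsilon^3/2\}$, so that $\int\psi\lesssim\log(1/\varepsilon)$. If $d=1$ or $\kappa\le0$, then $\varphi\le\psi(v\cdot e_y)$. Otherwise, average over the unit vectors $e\in\R^d$ orthogonal to $e_y$. Where $\varphi\ne0$,
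\[
\operatorname*{mean}_e\frac1{|\xi-\sqrt\kappa\,v\cdot e|}=\begin{cases}|\xi|/\xi_r^2,&d=2,\\ 1/\xi_r,&d=3,\end{cases}
\qquad\frac{\varepsilon^3}2\le|\xi-\sqrt\kappa\,v\cdot e|\le\frac2\varepsilon .
\]
Since $|\xi|\ge\xi_r$, it follows that $\varphi\le\operatorname{mean}_e\psi\big(v\cdot(e_y-\sqrt\kappa\,e)\big)$. In all cases, (\ref{arch}) and $\langle v'\rangle^2\le\vv^2+\langle v_*\rangle^2$ give
\[
\int\vv^2\varphi\,Q^+dv\lesssim\rho E\log(1/\varepsilon).
\]
Insert this in (\ref{Er}), use Proposition \ref{L2}, and take $\varepsilon=1/(2+H)$. This proves (\ref{log}).

\step2{Polynomial decay} By (\ref{max}), (\ref{p1}) and $\nu\gtrsim1$,
\[
\|F\|_\infty\lesssim1+\|Q^+/\nu\|_\infty\lesssim1+\|F\|_\infty^{5/6}\bar E^{2/3}.
\]
Hence $\|F\|_\infty+\|Q^+/\nu\|_\infty\lesssim\bar E^4$. In (\ref{p2}) use $\nu\ge\rho|v|$ for the first term and $\nu\gtrsim\vv$ for the second. For $|v|\ge1$ this gives
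\[
\vv^kQ^+/\nu\le H\big(\tfrac18+C\bar E^2|v|^{-1/3}\big).
\]
The right side is at most $H/2$ once $|v|\ge C'\bar E^6$. By (\ref{max}), $H\le H/2+C\bar E^{6k+4}$. With (\ref{log}) we obtain $H\lesssim(\log(2+H))^{6k+4}$, and therefore $H\le C_1$.

\step3{Gaussian decay} For $R\ge0$ let
\[
\varpi_R(v)=\exp(\zeta\min\{|v|^2,R\}),\qquad f=\varpi_RF,\qquad H(R)=\|\vv^kf\|_\infty .
\]
The function $H(R)$ is continuous, and $H(0)\le C_1$. Since $\varpi_R(v)\le\varpi_R(v')\varpi_R(v_*')$, we have $\varpi_RQ^+\le Q^+(f,f)$.

Suppose $H(R)\le K$. Then $0\le f-F\le\zeta K\vv^{2-k}$. If $\zeta K$ is below a fixed constant, the bound $\rho\gtrsim1$ gives, at every $x$,
\[
\|f\|_1\le2\rho,\qquad\|f\|_\infty+\|\vv^2f\|_1\lesssim1 .
\]
By (\ref{p2}) there is $N$, independent of $K$, such that $\vv^k\varpi_RQ^+/\nu\le K/2$ for $|v|\ge N$. For $|v|\le N$, (\ref{p1}) bounds the same quantity by a constant $C_2$ independent of $K$. If $\zeta\le1/(4\theta_+)$, then $|J|_\infty\|\overline\mu\|_w\le C_3$.

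Choose $K>2\max\{C_1,C_2,C_3\}$, and then $\zeta$ as required. By (\ref{max}), $H(R)\le K$ implies $H(R)\le K/2$. By continuity these bounds hold for all $R$. Letting $R\to\infty$ proves the proposition.
\end{proof}

\section{Continuation in the Knudsen Number}

We return to a general domain and $0\le\gamma\le1$. The next proposition reduces existence to an estimate on exact solutions.

\begin{proposition}\label{cont}
Fix $w$, $\lambda>0$ and $K>\|\overline\mu\|_w$. Assume that every normalized solution with $\alpha\|F\|_1\le\lambda$ and $\|F\|_w\le K$ satisfies
\[
\inf\vv^{-\gamma}\nu(F)>0,\qquad\cN(F,J)<K .
\]
Then there is a normalized solution with $\alpha\|F\|_1=\lambda$ and $\|F\|_w\le K$. In a shell with $\theta$ constant on each wall, the same statement holds within the class of symmetric solutions.
\end{proposition}

\begin{proof}
We truncate the equation and show that the truncation stays inactive along a branch of solutions. The topological argument is a form of Browder's continuation principle \cite{Br}.

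\step1{A compact map} Take $c_K$ from Lemma \ref{balance} and put $\alpha_1=2\lambda/c_K$. Let $\mathcal K$ be the closed convex subset of $L^1\times L^1$ formed by the pairs $(F,J)$ with
\[
0\le wF\le K,\qquad w|v\cdot\nabla_xF|\le K_1\vv,\qquad0\le J\le K_2,\qquad\int J=|\partial\Omega| .
\]
In the symmetric case we keep only symmetric pairs. For $0\le\alpha\le\alpha_1$ define $T_\alpha(F,J)=(F^\sharp,J^\sharp)$ by
\[
J^\sharp=z^{-1}\cF\cG(F,J,\alpha),\qquad F^\sharp=\min\{K/w,\ \cG(F,J^\sharp,\alpha)\},
\]
where $z$ is the mean of $\cF\cG(F,J,\alpha)$.

The attenuation factor along a chord is at least $\exp(-C\vv/|\bar v|)$, so $z\gtrsim1$. By Lemma \ref{view} and (\ref{g1}), $\cF\cG\le\cV J+C\lesssim1$. Along a chord, the derivative of $F^\sharp$ is either $0$ or $\alpha(Q^+(F,F)-\nu(F)F^\sharp)$. None of these bounds involves $K_1$ or $K_2$. We may therefore fix $K_1,K_2$ so that $T_\alpha\mathcal K\subset\mathcal K$.

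By Lemmas \ref{comp} and \ref{transport}(i), $T$ sends weakly-$*$ convergent sequences in $\mathcal K\times[0,\alpha_1]$ to strongly convergent ones. Thus it is continuous with relatively compact range, and
\[
\mathcal Z=\{(F,J,\alpha):\ T_\alpha(F,J)=(F,J)\}
\]
is compact.

\step2{The exact solutions} Let $\Sigma$ be the closed subset of $\mathcal Z$ on which $F=\cG(F,J,\alpha)$ and $\alpha\|F\|_1\le\lambda$. On $\Sigma$, conservation of mass gives $z=1$, so its points are normalized solutions. None of them has $\alpha=\alpha_1$. On the other hand, every point of $\mathcal Z$ with $\alpha=0$ lies in $\Sigma$. Indeed, there $J=\cV J$, so $J=1$, and $\|\overline\mu\|_w<K$.

Suppose the conclusion is false, so that $\alpha\|F\|_1<\lambda$ on $\Sigma$. We show that $\Sigma$ is open in $\mathcal Z$. Let $(F_j,J_j,\alpha_j)\in\mathcal Z$ converge to $(F,J,\alpha)\in\Sigma$, and put $G_j=\cG(F_j,J_j,\alpha_j)$. Lemma \ref{transport}(ii) gives $\cF G_j\to J$ uniformly. Hence $z_j\to1$ and $J_j\to J$ uniformly. The same lemma now gives $\sup_x\int|\bar v||G_j-F|\,dv\to0$. As $|F_j-F|\le\min\{K/w,|G_j-F|\}$, we get $\|F_j-F\|_{\infty,1}\to0$.

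By (\ref{g2}) and the lower bound on $\nu(F)$, $\cN(F_j,J_j)\to\cN(F,J)<K$. For large $j$, (\ref{N}) gives $F_j=G_j$, and so $(F_j,J_j,\alpha_j)\in\Sigma$.

\step3{Conclusion} Choose a continuous function $\chi:\mathcal K\times[0,\alpha_1]\to[0,1]$ equal to $1$ on $\Sigma$ and to $0$ on $\mathcal Z\setminus\Sigma$. By Schauder's theorem, the map
\[
(F,J,\alpha)\mapsto\big(T_\alpha(F,J),\ \alpha_1\chi(F,J,\alpha)\big)
\]
has a fixed point. This point lies either in $\Sigma$ with $\alpha=\alpha_1$, or in $\mathcal Z\setminus\Sigma$ with $\alpha=0$. Step 2 excludes both.
\end{proof}

\section{Existence, Uniqueness and Continuity}

\begin{proof}[Proof of Theorem \ref{main1}]

\noindent{\it Existence and bounds.} Propositions \ref{L2} and \ref{Linf} verify the hypothesis of Proposition \ref{cont} in the symmetric class, with $\lambda=M/\Kn$ and any large enough $K$. This gives a solution. They also show that $\|F\|_1$ is bounded above and below for normalized solutions. The stated bounds follow on multiplying by $M/\|F\|_1$.

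\medskip\noindent{\it Continuity.} The argument applies in any domain, to a normalized solution with $\alpha>0$, $\|F\|_w<\infty$, $\inf\nu(F)>0$ and continuous $\theta$. The function $\tb$ is continuous at each point outside $\mathfrak S$ with $\bar v\ne0$. By Sard's theorem, for every $x\in\overline\Omega$ this covers almost every $v$.

Approximate $F$ and $J$ in $L^1$ by continuous non-negative functions $F_j$ and $J_j$, with $\|F_j\|_w$ and $|J_j|_\infty$ bounded. Then $G_j=\cG(F_j,J_j,\alpha)$ is continuous at those points. By dominated convergence, $\cF G_j$ is continuous, and $x\mapsto|\bar v|G_j(x,\cdot)$ is continuous into $L^1(\R^3)$.

Lemma \ref{transport}(ii) shows first that $J$ is continuous, so we may take $J_j=J$. It then shows, together with the Gaussian bound, that $x\mapsto F(x,\cdot)$ is continuous into $L^1(\R^3)$. By (\ref{g2}), $\nu(F)$ and $Q^+(F,F)$ are continuous in $x$, locally uniformly in $v$. They are also continuous in $v$, by (\ref{g2}) and approximation of $F(x,\cdot)$ by continuous functions. Formula (\ref{mild}) now defines a representative that is continuous outside $\mathfrak S$. At interior points with $\bar v=0$ its value is $Q^+(F,F)/\nu(F)$.
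\end{proof}

For Theorem \ref{main2}, the following lemma replaces Sections 3 and 4.

\begin{lemma}\label{limit}
Let $(F_j,J_j,\alpha_j)$ be normalized solutions with wall temperatures $\theta_j$. Suppose $\|F_j\|_w$ is bounded, $\alpha_j\to\alpha$ and $\alpha_j\osc\theta_j\to0$. Then, along a subsequence, there are functions $\underline\mu\le F_j^*\le\overline\mu$ such that
\[
|J_j-1|_\infty+\|F_j-F_j^*\|_{\infty,1}\to0 .
\]
If $\alpha>0$, then also $\theta_j\to\theta_0$ and $F_j\to\mu_{\theta_0}$ in $L^1$, for a constant $\theta_0$.
\end{lemma}

\begin{proof}
Let $\alpha=0$. Apply Lemma \ref{transport}(ii) with the comparison data $(0,0,J_j,\theta_j)$. It gives $|J_j-\cV J_j|_\infty\to0$, so $J_j\to1$ uniformly by Lemma \ref{view}. We may then take $F_j^*=\mu_{\theta_j}(\xb,v)$.

Let $\alpha>0$. Along a subsequence, $\theta_j$ converges in $L^1$ to a constant $\theta_0$; write $\mu=\mu_{\theta_0}$. By Lemmas \ref{comp} and \ref{transport}(i), first $J_j$ and then $F_j$ converge in $L^1$ to a normalized solution with wall temperature $\theta_0$. Lemma \ref{balance}, with both temperature bounds equal to $\theta_0$, gives $D=0$ for this limit. Hence $Q(F,F)=0$, so $F=J(\xb)\mu$ and $J=\cV J$. Therefore $J=1$ and $F=\mu$.

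Lemma \ref{transport}(ii) now gives $J_j\to1$ uniformly. Apply it again with
\[
F_j^*=G[\alpha\nu(\mu),\alpha\nu(\mu)\mu,1,\theta_j],
\]
which is a convex combination of $\mu$ and $\mu_{\theta_j}(\xb,v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]

\noindent{\it Existence.} Take $w=\vv^8e^{\zeta|v|^2}$ and put
\[
K_*=1+\max\Big\{\|\overline\mu\|_w,\ \Big\|\frac{Q^+(\overline\mu,\overline\mu)}{\nu(\underline\mu)}\Big\|_w\Big\},\qquad c_*=\frac{|\Omega|}2\int\underline\mu\,dv .
\]
By (\ref{g2}), the subsequence in Lemma \ref{limit} satisfies, for large $j$,
\begin{equation}\label{good}
\nu(F_j)\ge\tfrac12\nu(\underline\mu)\gtrsim\vv^\gamma,\qquad\cN(F_j,J_j)<K_*,\qquad\|F_j\|_1\ge c_* .
\end{equation}
Let $\lambda=M/\Kn$. A normalized solution with $\|F\|_w\le K_*$ and $\alpha\|F\|_1\le\lambda$ has $\alpha\lesssim\lambda$, by Lemma \ref{balance}. If $\delta$ in (\ref{small}) is small enough, all such solutions satisfy (\ref{good}). Otherwise a sequence of exceptions with $\delta\to0$ would contradict Lemma \ref{limit}. Proposition \ref{cont} thus gives a solution, with $K_0=K_*/c_*$. Its continuity was proved above.

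\medskip\noindent{\it Uniqueness.} Replace $\zeta$ by $\zeta/2$ in $w$, so that the solutions in question satisfy $\|F\|_w\lesssim M$. Their mean flux is comparable to $M$. The upper bound is clear. For the lower bound, half of the mass lies in a fixed compact set of velocities with $\bar v\ne0$. On that set the attenuation factor along a chord is bounded below, because $\Kn^{-1}\nu(F)\lesssim\Lambda\vv$. Now use (\ref{chord}).

Suppose that uniqueness fails along a sequence of data with $\delta\to0$. Divide both solutions by the mean flux of the first. We obtain $F_j\ne\tilde F_j$, bounded in $\|\cdot\|_w$, with equal masses and the same coefficient $\alpha_j$. Passing to subsequences, $\alpha_j\to\alpha$, and Lemma \ref{limit} applies to $F_j$ and to the normalized multiple of $\tilde F_j$. In particular $\nu(F_j)\gtrsim\vv^\gamma$. Put
\[
f_j=\frac{F_j-\tilde F_j}{\|F_j-\tilde F_j\|_w},\qquad I_j=\cF f_j,\qquad S_j=Q^+(f_j,F_j+\tilde F_j)-\nu(f_j)\tilde F_j .
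\]
Then $f_j=G[\alpha_j\nu(F_j),\alpha_jS_j,I_j,\theta_j]$ and $\iint f_j=0$. It suffices to prove that, along a subsequence,
\begin{equation}\label{goal}
|I_j|_\infty+\|f_j\|_{\infty,1}\to0 .
\end{equation}
Indeed, (\ref{g2}) and (\ref{max}) then give $\|f_j\|_w\to0$, whereas $\|f_j\|_w=1$.

\medskip\noindent{\it Case $\alpha=0$.} Lemmas \ref{transport}(ii) and \ref{view} show that $I_j$ tends uniformly to a constant $I$, and that $\|f_j-I\mu_{\theta_j}(\xb,v)\|_{\infty,1}\to0$. Since $\iint f_j=0$, we have $I=0$. This is (\ref{goal}).

\medskip\noindent{\it Case $\alpha>0$.} Since their masses agree, $F_j$ and $\tilde F_j$ both tend to $\mu=\mu_{\theta_0}$. By Lemmas \ref{comp} and \ref{transport}(i), $I_j\to I$ and $f_j\to f$ in $L^1$, where
\[
v\cdot\nabla_xf+\alpha\mathcal Lf=0,\qquad f|_{\gamma_-}=I\mu,\qquad I=\cF f,\qquad\iint f=0 .
\]
Here $\mathcal Lf=\nu(\mu)f+\nu(f)\mu-2Q^+(f,\mu)$ is symmetric and non-negative in $L^2(\mu^{-1}dv)$ \cite{CIP}.

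We check that $f$ belongs to this space. Let $\zeta_w$ be the Gaussian exponent of $w$. Choose $\zeta'>0$ with $\frac1{4\theta_0}<\zeta_w+\zeta'<\frac1{2\theta_0}$, and let $\varpi_R=\exp(\zeta'\min\{|v|^2,R\})$. As $\varpi_R|Q^+(f,\mu)|\le Q^+(\varpi_R|f|,\varpi_R\mu)$, the bounds (\ref{g1}) and (\ref{max}) give
\[
w\varpi_R|f|\le C+C\vv^{-1}\|\varpi_Rf\|_w ,
\]
uniformly in $R$. The last term is absorbed for large $|v|$. For bounded $|v|$ the left side is bounded uniformly in $R$. Letting $R\to\infty$ shows that $f^2/\mu$ has Gaussian decay.

We may now multiply the equation by $f/\mu$ and integrate:
\[
\frac12\int_{\gamma_+}\frac{(f-I\mu)^2}\mu\,d\gamma+\alpha\iint\frac{f\,\mathcal Lf}\mu=0 .
\]
Thus $\mathcal Lf=0$, so $f=I(\xb)\mu$ and $I=\cV I$. By Lemma \ref{view} and the zero mass condition, $I=0$ and $f=0$.

Since $f_j\to0$ in $L^1$, (\ref{g2}) lets us apply Lemma \ref{transport}(ii) with the comparison data $(\alpha_j\nu(F_j),0,0,\theta_j)$. It gives first $|I_j|_\infty\to0$ and then $\|f_j\|_{\infty,1}\to0$. This proves (\ref{goal}).
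\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{main1}, all symmetric solutions satisfy $F\le CMe^{-\zeta|v|^2}$, and we may take $\zeta<1/(2\theta_+)$. Since $\osc\theta\lesssim|\theta_1-\theta_2|$, Theorem \ref{main2} applies with $K=\max\{C,K_0\}$.
\end{proof}

\end{document}
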